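\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,natbib,fullpage}

\newcommand{\E}{\mathbb E}
\newcommand{\bl}[1]{{\mathbf #1}}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\title{Uniformly smaller $p$-values in the analysis of covariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article shows that the two-sided $t$-test for a treatment effect is inadmissible when three or more covariates are sampled from a normal population, independently of treatment. We give an explicit $p$-value that is exactly uniform under the null hypothesis, conditionally on the covariates, and that is stochastically smaller than the usual $p$-value under every alternative, on average over the covariates. The construction uses the chance imbalance in the covariates as indirect information about the sign of the effect. It needs no knowledge of the regression coefficients, the error variance or the covariate distribution's parameters. Inverting the test gives an interval with exact conditional coverage and uniformly smaller expected length than Student's interval. With one or two covariates, no conditionally valid test improves on the $t$-test. The improvement guaranteed in finite samples is small, but a related $p$-value has a non-vanishing advantage when the number of covariates is proportional to the sample size.
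\end{abstract}

\section{Introduction}

Randomized experiments are routinely analyzed by regressing the outcome on the treatment and on baseline covariates, and then reporting the $t$-test for the treatment coefficient. The standard justification treats the covariates as fixed. The $t$-test is then uniformly most powerful unbiased (UMPU), and is therefore admissible \citep{lehmann_romano_2005}. Admissibility results are also available for the corresponding interval \citep{kabaila_giri_leeb_2010,leeb_kabaila_2017}. In most experiments, however, the covariates are sampled along with the subjects, and the power of a planned analysis is an average over their possible values. One may ask whether the $t$-test remains admissible with respect to this average power.

For point estimation the analogous question has been answered. \citet{brown_1990} showed that the least-squares estimator of an intercept is inadmissible when there are enough random covariates, even though the covariates are ancillary. This is known as the ancillarity paradox. \citet{spiess_2017} showed that shrinking the coefficients of three or more covariates improves on the least-squares estimator of a randomized treatment effect, and \citet{wang_1999} found a version of the paradox for the estimation of a coverage indicator. The testing problem goes back at least to \citet{cochran_bliss_1948}. \citet{marden_perlman_1980} characterized the tests that are admissible among those invariant under a group that includes all shifts of the covariate coefficients. To our knowledge, the admissibility of the $t$-test at conventional levels, without an invariance restriction, has remained unresolved.

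Part of the difficulty is in deciding what should count as an improvement. Average power can sometimes be bought by letting the error rate depend on an ancillary statistic \citep{cox_1958}, but a test of this kind may be invalid for the design that was actually observed. We therefore ask for more: a test that has exact level for every value of the covariates, and higher average power than the $t$-test at every alternative. In this article it is shown that, for normal covariates, such a test exists if and only if there are at least three of them. In that case a single $p$-value gives an improvement at all levels simultaneously. The $t$-test is then neither admissible nor UMPU, and the ancillarity paradox persists under a requirement of conditional validity.

The main idea comes from \citet{hoff_2019}. A two-sided test may favor one tail over the other by an amount chosen from data that are independent of the test statistic, and it keeps its level however poor that choice is. Hoff calls the resulting $p$-values ``frequentist, assisted by Bayes'' (FAB). They build on the intervals of \citet{pratt_1963}, \citet{yu_hoff_2018} and \citet{hoff_yu_2019}. A related test that infers the sign of a coefficient from sparsity was given by \citet{sengupta_janson_2024}. These methods gain power when an assumption about the other parameters is accurate, and for a fixed design they must lose power somewhere else. Our contribution is to show that randomization can take the place of such an assumption. We choose the asymmetry with a statistic modeled on the estimator of \citet{james_stein_1961}, and prove that its gains outweigh its losses at every parameter value.

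Section 2 describes a class of conditionally exact $p$-values and their power. Section 3 contains the dominance theorem and its extensions to intervals, non-normal covariates and one-sided tests. Section 4 shows that three covariates are necessary, and examines the size of the gain when there are many. Remaining questions are discussed in Section 5.

\section{Conditionally exact $p$-values}

\subsection{Direct and indirect information about a treatment effect}

Consider testing $\delta=0$ in the model
\begin{equation}
\bs y=\delta\bl x+\bl W\bs\beta+\sigma\bs e,\qquad \bs e\sim N_n(\bl 0,\bl I),
\label{eqn:model}
\end{equation}
where $\bl x$ is a fixed unit vector, $\bl W$ is an observed $n\times r$ random matrix independent of $\bs e$, and $\delta$, $\bs\beta$ and $\sigma>0$ are unknown. We assume that $(\bl x,\bl W)$ has full column rank almost surely. We write $m=n-r$ and $\nu=m-1$, and assume $m\geq2$. Probabilities are averaged over $\bl W$ unless stated otherwise.

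We call $\bl W$ \emph{spherical} if $\bl O\bl W$ has the same distribution as $\bl W$ for every orthogonal matrix $\bl O$. The usual analysis of covariance is of this form. Suppose that the subjects' covariates are i.i.d.\ normal with any mean and nonsingular covariance, and that treatment is assigned independently of them. Condition on the assignment, and remove the intercept and any other fixed regressors by passing to an orthonormal basis for their orthogonal complement. After rescaling $\bl x$, this gives (\ref{eqn:model}) with rows of $\bl W$ that are i.i.d.\ mean-zero normal vectors.

Let $\bl P$ be the projection onto the column space of $\bl W$, and define
\[
a=\|\bl P\bl x\|,\quad s=\sqrt{1-a^2},\quad \bs U=\bl P\bs y,\quad q=\|(\bl I-\bl P)\bs y\|,\quad C=\frac{\bl x^\top(\bl I-\bl P)\bs y}{sq}.
\]
The direct information about $\delta$ is the partial correlation $C$, which is equivalent to the $t$-statistic $T=\sqrt\nu\,C/\sqrt{1-C^2}$. If $\delta=0$ then $C$ is independent of $(\bl W,\bs U,q)$ and has density
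\[
f(t)=f(0)(1-t^2)^{(\nu-2)/2},\qquad -1<t<1.
\]
Let $\bar F$ be the upper tail function of this density, let $t(u)=\bar F^{-1}(u)$, and let $c_\alpha=t(\alpha/2)$ be the critical value of the $t$-test on this scale.

We refer to $(\bl W,\bs U,q)$ as the indirect information. It can be used to divide the error rate unequally between the tails, as with the spending functions of \citet{yu_hoff_2018}. For $|\omega|<1$, define
\[
p(\omega)=\min\left\{\frac{2\bar F(C)}{1+\omega},\ \frac{2[1-\bar F(C)]}{1-\omega}\right\},
\]
so that $p(0)$ is the usual $p$-value. The following is the basic observation of \citet{hoff_2019}, in the form needed here.

\begin{thm}
\label{thm:exact}
Let $\omega\in(-1,1)$ be a function of $(\bl W,\bs U,q)$. If $\delta=0$, then $p(\omega)$ is uniform on $(0,1)$ conditionally on $\bl W$.
\end{thm}
\begin{proof}
For $0<\alpha<1$, we have $p(\omega)>\alpha$ if and only if
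\begin{equation}
\alpha/2<\bar F(C)-\alpha\omega/2<1-\alpha/2.
\label{eqn:accept}
\end{equation}
This restricts $\bar F(C)$ to a subinterval of $(0,1)$ of length $1-\alpha$. Given $(\bl W,\bs U,q)$, the interval is fixed and $\bar F(C)$ is uniform.
\end{proof}

To see why the indirect information is useful, note that $\bs U$ has conditional mean $\bl W\bs\beta+\delta\bl P\bl x$. The vector $\bl P\bl x$ is the chance imbalance between treatment and covariates. Its direction is unrelated to $\bl W\bs\beta$, and so $\bl x^\top\bl P\bs y$ tends to have the sign of $\delta$. This evidence is weaker when $\bl W\bs\beta$ is large, and should then be discounted. We therefore take
\begin{equation}
\omega=\varepsilon\,\frac{s}{1+a\sqrt m}\;\frac{\tau\,\bl x^\top\bl P\bs y}{\tau^2+\|\bl P\bs y\|^2},\qquad \tau=q/\sqrt m,
\label{eqn:omega}
\end{equation}
where $\varepsilon>0$ is a constant. This statistic is unchanged by rescaling $\bs y$, and it depends on $\bl W$ only through $\bl P$.

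\subsection{Power of an asymmetric test}

Take $\sigma=1$ and write $\lambda=\delta sq$. Given $\bl W$, the pair $(q,C)$ is independent of $\bs U$, and its density relative to its null distribution is $\exp(\lambda C-\delta^2s^2/2)$. Let $\E^*$ denote expectation when $(\bl W,\bs U)$ has its actual distribution and $q$ is an independent $\chi_m$ variable. By (\ref{eqn:accept}) and the symmetry $t(1-u)=-t(u)$,
\begin{equation}
\Pr(p(\omega)>\alpha)=\int_{\alpha/2}^{1/2}\E^*\big[e^{-\delta^2s^2/2}S(\omega)\big]\,du,
\label{eqn:power}
\end{equation}
where, suppressing the dependence on $u$,
\[
S(z)=e^{\lambda g(z)}+e^{-\lambda g(-z)},\qquad g(z)=t(u+\alpha z/2).
\]
Write $t_0=g(0)\in[0,c_\alpha]$ and $\mu=-g'(0)>0$. To compare $S(\omega)$ with $S(0)$ at all levels at once, we need bounds on $g$ that do not deteriorate as $\alpha$ approaches zero or one.

\begin{lem}
\label{lem:quantile}
For $0\le t<1$,
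\begin{equation}
(1-t^2)f(t)\geq\max\{\nu t,\ 0.45\sqrt m\}\,\bar F(t).
\label{eqn:tail}
\end{equation}
For $\alpha/2\le u\le1/2$ and $|z|<1$,
\[
\mu\le\frac{4.5(1-t_0)}{\sqrt m},\qquad |g''(z)|\le\frac{|g'(z)|}{1-|z|},\qquad 1-|z|\le\frac{|g'(z)|}{\mu}\le\frac1{1-|z|}.
\]
\end{lem}
\begin{proof}
We have $(1-t^2)f(t)=\int_t^1\nu wf(w)\,dw\geq\nu t\bar F(t)$. This inequality implies that $\bar F(t)/(1-t^2)^{\nu/2}$ has a nonpositive derivative, so $(1-t^2)f(t)\geq2f(0)\bar F(t)$. Now $f(0)/\sqrt\nu$ is the $t_\nu$ density at zero, which is at least $1/\pi$. Since $\nu\geq m/2$, we have $2f(0)\geq0.45\sqrt m$, which proves (\ref{eqn:tail}).

Next, $g'=-\alpha/[2f(g)]$. Since $\alpha/2\le\bar F(t_0)$, (\ref{eqn:tail}) gives $\mu\le(1-t_0^2)/(0.45\sqrt m)$, and the bound on $\mu$ follows. Using (\ref{eqn:tail}) again, with $|\nu-2|\le\nu$,
\[
\left|\frac{g''}{g'}\right|=\frac{\alpha|\nu-2||g|}{2(1-g^2)f(g)}\le\frac{\alpha}{2\bar F(|g|)}\le\frac1{1-|z|},
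\]
because $\bar F(|g(z)|)=\min\{u+\alpha z/2,\,1-u-\alpha z/2\}\geq\alpha(1-|z|)/2$. Integrating this bound gives the last assertion.
\end{proof}

\section{Dominance with three or more covariates}

\subsection{Averaging over the direction of imbalance}

The gain from an asymmetric test is roughly linear in $\omega$, and the loss is roughly quadratic. The next result shows that in three or more dimensions both are governed by a single quantity $N$. Its first part uses the divergence theorem as in the theory of shrinkage estimation for spherical distributions \citep{brandwein_strawderman_1991}.

\begin{lem}
\label{lem:sphere}
Let $\bl v$ be uniform on the unit sphere in $\mathbb R^r$, with $r\geq3$. For fixed $\bs\eta\in\mathbb R^r$ and $\tau,\rho>0$, define
\[
H=\frac{\bl v^\top(\bs\eta+\rho\bl v)}{\tau^2+\|\bs\eta+\rho\bl v\|^2},\qquad N=\frac1{\tau^2+\|\bs\eta\|^2+\rho^2},\qquad H_0=N\bl v^\top\bs\eta.
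\]
Then $H_0$ is symmetric about zero, $|H|$ and $|H_0|$ are at most $1/(2\tau)$, and
\[
\E[H]\geq\rho N/3,\qquad \E[H^2]\le2N,\qquad \E|H-H_0|\le3\rho N.
\]
\end{lem}
\begin{proof}
The symmetry is clear, and the pointwise bounds follow from $w/(\tau^2+w^2)\le1/(2\tau)$.

By the divergence theorem, $\E[H]$ is $\rho/r$ times the average of the divergence of $\bl w/(\tau^2+\|\bl w\|^2)$ over the ball with center $\bs\eta$ and radius $\rho$. This divergence is at least $(r-2)/(\tau^2+\|\bl w\|^2)$, whose average is at least $(r-2)N$ by Jensen's inequality. Hence $\E[H]\geq\rho N(r-2)/r\geq\rho N/3$.

For the second moment, let $X=\bl v^\top\bs\eta$, $A=\tau^2+\|\bs\eta\|^2$ and $D=A+\rho^2+2\rho X$. Then $H=(X+\rho)/D$, and so
\[
2\rho H=1-\Pi,\qquad \Pi=(A-\rho^2)/D.
\]
A coordinate of a uniform point on the sphere in $\mathbb R^3$ is uniform on $[-1,1]$. Projecting $\bl v$ onto a three-dimensional subspace containing $\bs\eta$, we may therefore write $X=BV$, where $V$ is uniform on $[-1,1]$ and is independent of $B\in[0,\|\bs\eta\|]$. Integrating over $V$ and using $B^2<A$,
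\[
\E[\Pi^2\mid B]=\frac{(A-\rho^2)^2}{(A+\rho^2)^2-4\rho^2B^2}\le1.
\]
Thus $4\rho^2\E[H^2]\le2-2\E[\Pi]$. If $A\geq\rho^2$, Jensen's inequality gives $\E[\Pi]\geq(A-\rho^2)N=1-2\rho^2N$, so $\E[H^2]\le N$. If $A<\rho^2$, then $\E[\Pi]\geq-1$ gives $\E[H^2]\le1/\rho^2\le2N$.

Finally, rearranging $HD=X+\rho$ gives $H-H_0=\rho N(1-2XH)$. By the Cauchy--Schwarz inequality, $\E|XH|\le(2N\|\bs\eta\|^2/r)^{1/2}\le1$.
\end{proof}

\subsection{A uniformly more powerful test}

Lemma \ref{lem:sphere} is not sufficient on its own. For a fixed value of $s$, a wrong guess at the sign becomes exponentially more costly, relative to a correct one, as $|\delta|$ grows. However, when $|\delta|$ is large, most type II errors come from poorly balanced designs, for which $\delta s$ is moderate. The last step of the following proof uses this by integrating over $s$ and $q$ jointly.

\begin{thm}
\label{thm:main}
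Let $\bl W$ be spherical with $r\geq3$, let $0<\alpha<1$, and define $\omega$ by (\ref{eqn:omega}) with
\begin{equation}
0<\varepsilon\le\frac1{200(1+c_\alpha\sqrt m)}.
\label{eqn:eps}
\end{equation}
Then for every $\delta\neq0$, $\bs\beta$ and $\sigma$,
\[
\Pr(p(\omega)\le\alpha)>\Pr(p(0)\le\alpha).
\]
In particular, if $\varepsilon=1/[200(1+\sqrt m)]$ then this holds for all $\alpha\in(0,1)$ simultaneously.
\end{thm}

\begin{proof}
By scale invariance we may take $\sigma=1$. Changing the sign of $\bl x$ changes the signs of $\delta$, $C$ and $\omega$ but not the $p$-values, so we may take $\delta>0$.

\medskip\noindent\emph{Reduction to a random direction.}
Replace $\bl W$ by $\bl O\bl W$, where $\bl O$ is an independent uniformly distributed orthogonal matrix, and then multiply all of the data by $\bl O^\top$. Neither step changes the distribution of the $p$-values. We may therefore hold $\bl W$ fixed and let $\bl x$ be uniform on the unit sphere. Then $\bl v=\bl P\bl x/a$ is uniform on the unit sphere of the column space of $\bl W$, and $s$ has density proportional to $s^{m-1}a^{r-2}$ on $(0,1)$. Also
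\[
\bs U=\bs\eta+\rho\bl v,\qquad \bs\eta=\bl W\bs\beta+\bl P\bs e,\qquad \rho=\delta a,
\]
and $\bl v$, $s$, $\bs\eta$ and $q$ are independent under $\E^*$. In the notation of Lemma \ref{lem:sphere},
\[
\omega=hH,\qquad h=\frac{\varepsilon sa\tau}{1+a\sqrt m}.
\]
Both $|hH|$ and $|hH_0|$ are at most $\bar\omega=\varepsilon/(2\sqrt m)<0.002$. By (\ref{eqn:power}), it suffices to fix $u$ and $\bs\eta$ and to show that $e^{-\delta^2s^2/2}[S(0)-S(\omega)]$ has positive expectation over $(\bl v,s,q)$.

\medskip\noindent\emph{Expansion of $S$.}
Let $\zeta=\delta s$, so that $\lambda=\zeta q$, and define
\[
R=(\zeta^2+q^2)/2,\qquad L=R-\lambda t_0,\qquad \ell=L/m.
\]
Since $\lambda\le R$, we have $\lambda(1-t_0)\le R(1-t_0)\le L$. For $|z|\le\bar\omega$, Lemma \ref{lem:quantile} then gives
\[
\lambda|g(z)-t_0|\le\lambda\mu\bar\omega/(1-\bar\omega)\le2.26\,\varepsilon\ell\le0.012\,\ell.
\]
Set $M=\lambda\mu\cosh(\lambda t_0)$ and $\Gamma=1.005\,e^{0.012\ell}$, noting that $(1-\bar\omega)^{-2}\le1.005$. Write $S(z)-S(0)=S_1(z)+S_2(z)$, where
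\begin{align*}
S_1(z)&=\sinh\lambda g(z)-\sinh\lambda g(-z),\\
S_2(z)&=\cosh\lambda g(z)+\cosh\lambda g(-z)-2\cosh\lambda t_0.
\end{align*}
For $|z|\le\bar\omega$, the quantity $-\lambda g'(z)\cosh\lambda g(z)$ lies between $M/\Gamma$ and $M\Gamma$. Therefore
\begin{equation}
|S_1'(z)+2M|\le2M(\Gamma-1).
\label{eqn:odd}
\end{equation}
The second derivative of $\cosh\lambda g$ is $\lambda^2(g')^2\cosh\lambda g+\lambda g''\sinh\lambda g$. We bound it using Lemma \ref{lem:quantile}, together with $|\sinh w|\le\min(1,|w|)\cosh w$ and $|g|\le t_0+\mu$. This gives
\begin{equation}
S_2(z)\le z^2M\Gamma\,[\,2\lambda\mu+\min(1,\lambda t_0)\,].
\label{eqn:even}
\end{equation}

\medskip\noindent\emph{Expectation over $\bl v$.}
The function $S_1(z)+2Mz$ is odd, so it has expectation zero at $z=hH_0$. By (\ref{eqn:odd}) and Lemma \ref{lem:sphere},
\[
\E_{\bl v}[S_1(\omega)]\le-2Mh\,\E[H]+2M(\Gamma-1)h\,\E|H-H_0|\le-\tfrac23Mh\rho N\,[1-9(\Gamma-1)].
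\]
Combining this with (\ref{eqn:even}) and $\E[H^2]\le2N$,
\[
\E_{\bl v}[S(0)-S(\omega)]\geq\tfrac23Mh\rho N\left\{1-9(\Gamma-1)-3\Gamma\,\frac h\rho\,[\,2\lambda\mu+\min(1,\lambda t_0)\,]\right\}.
\]
Now $h\lambda/\rho\le\varepsilon q^2/\sqrt m\le2\varepsilon R/\sqrt m$, and so
\begin{equation}
2h\lambda\mu/\rho\le18\,\varepsilon R(1-t_0)/m\le18\,\varepsilon\ell.
\label{eqn:loss}
\end{equation}
Since $R=L+\lambda t_0$, we have $R\min(1,\lambda t_0)\le\lambda t_0(L+1)$. Using $m\geq2$,
\[
\frac h\rho\min(1,\lambda t_0)\le\frac{2\varepsilon t_0(L+1)}{\sqrt m}\le\varepsilon c_\alpha\sqrt m\,(2\ell+1).
\]
By (\ref{eqn:eps}), these two bounds sum to at most $(18\ell+1)/200$. Hence
\begin{equation}
\E_{\bl v}[S(0)-S(\omega)]\geq\tfrac23Mh\rho N\,K(L),\qquad K(L)=10-\Gamma\,(9.015+0.27\,\ell).
\label{eqn:lower}
\end{equation}

\medskip\noindent\emph{Expectation over $s$ and $q$.}
Multiply the right side of (\ref{eqn:lower}) by $e^{-\zeta^2/2}$ and by the densities of $s$ and $q$, and change variables from $s$ to $\zeta$. Note that $h\rho=\varepsilon\lambda a^2/[\sqrt m(1+a\sqrt m)]$. Up to a positive constant, the result is $\lambda^{m+1}e^{-L}GK(L)$, where $G=0$ for $\zeta\geq\delta$, and otherwise
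\[
G=(1+e^{-2\lambda t_0})\times a^{r-3}\times\frac{a}{1+a\sqrt m}\times\frac1{(q^2/m+\|\bs\eta\|^2)/a^2+\delta^2}.
\]
We integrate in polar coordinates over the quadrant $\zeta,q>0$. Along each ray from the origin, $\lambda$ and $R$ are positive multiples of $L$, and the radial measure is $dR$. Moving outward along the ray, $\lambda$ and $q$ increase and $a=(1-\zeta^2/\delta^2)^{1/2}$ decreases, so every factor of $G$ is nonincreasing. Also, $G$ is bounded and is positive near the origin.

The integral along the ray is thus a positive multiple of $\E[GK(L)]$, where $L$ has a gamma distribution with shape $m+2$ and unit scale. Since $K$ is decreasing, Chebyshev's association inequality gives $\E[GK(L)]\geq\E[G]\,\E[K(L)]$. It remains to show that $\E[K(L)]>0$.

By Bernoulli's inequality, $(1-0.012/m)^{m/2}\geq0.994$. Therefore
\begin{align*}
\E[e^{0.012\ell}]&=(1-0.012/m)^{-(m+2)}\le0.994^{-4}<1.025,\\
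\E[\ell e^{0.012\ell}]&=\tfrac{m+2}m(1-0.012/m)^{-(m+3)}\le2\times0.994^{-5}<2.07.
\end{align*}
It follows that $\E[K(L)]>10-1.005\,(9.015\times1.025+0.27\times2.07)>0.15$.
\end{proof}

Together, Theorems \ref{thm:exact} and \ref{thm:main} show that the $t$-test is inadmissible at every level and for every sample size at which it is defined. The proof also covers arbitrary fixed covariates with a spherically distributed treatment vector, such as a vector of i.i.d.\ normal doses.

\subsection{Intervals, non-normal covariates and one-sided tests}

To test $\delta=d$, we compute the $p$-value with $\bs y-d\bl x$ in place of $\bs y$. Let $\mathcal I$ be the set of values of $d$ for which this $p$-value exceeds $\alpha$.

\begin{cor}
\label{cor:interval}
Under the conditions of Theorem \ref{thm:main}, $\mathcal I$ is almost surely a bounded interval, and it has coverage $1-\alpha$ conditionally on $\bl W$. For every $(\delta,\bs\beta,\sigma)$, it is less likely than Student's interval to contain any given false value, and it has strictly smaller expected length.
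\end{cor}
\begin{proof}
The statements about coverage are Theorems \ref{thm:exact} and \ref{thm:main}. Expected length is the integral over $d$ of the probability of containing $d$ \citep{pratt_1961}. It is finite for Student's interval because $\E[1/s]<\infty$, so the strict inequality carries over.

To see that $\mathcal I$ is an interval, regard the statistics as functions of $d$ and let $Q=\bar F(C)-\alpha\omega/2$. By (\ref{eqn:accept}), $\mathcal I=\{d:\alpha/2<Q<1-\alpha/2\}$. Differentiating in $d$ gives
\[
C'=-s(1-C^2)/q,\qquad \bs U'=-a\bl v,\qquad |\tau'|\le s/\sqrt m.
\]
The derivatives of $\tau\bl v^\top\bs U/(\tau^2+\|\bs U\|^2)$ with respect to $\bl v^\top\bs U$ and $\tau$ are each at most $1/\tau$ in absolute value, so $|\omega'|\le2\varepsilon s/\tau$. Wherever $\alpha/2\le Q\le1-\alpha/2$, we have $\bar F(|C|)\geq\alpha(1-\bar\omega)/2$. At such points (\ref{eqn:tail}) gives
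\[
Q'\geq(s/q)(1-C^2)f(C)-\alpha\varepsilon s/\tau\geq(0.22-\varepsilon)\,\alpha s/\tau>0.
\]
Since $Q<\alpha/2$ for large negative $d$ and $Q>1-\alpha/2$ for large positive $d$, the function $Q$ crosses each of these two levels exactly once.
\end{proof}

Normality of the covariates allows one test to work for a whole family of covariate distributions. It is not needed for inadmissibility.

\begin{cor}
Let $r\geq3$, and suppose that $\bl W$ has a known density $w$ with $w\geq k>0$ on a Frobenius ball $\mathcal B$ centered at zero. Then there is a randomized $p$-value that is conditionally uniform when $\delta=0$, and that gives greater power than the $t$-test at every level and every alternative.
\end{cor}
\begin{proof}
Report $p(\omega)$ with probability $k\,1(\bl W\in\mathcal B)/w(\bl W)$, and report $p(0)$ otherwise. The gain in power is $k\,\mathrm{vol}(\mathcal B)$ times the gain when $\bl W$ is uniform on $\mathcal B$, and that distribution is spherical.
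\end{proof}

\noindent In a model with an intercept, the condition holds if the subjects' covariates are i.i.d.\ with a known density that is positive and continuous at some point.

A one-sided test has no second tail from which to borrow, but it can move its error rate between designs. The resulting test is exact only on average over $\bl W$.

\begin{thm}
Let $\bl W$ be spherical with $r\geq3$, let $0<\alpha<1/2$, and let $\varepsilon$ satisfy (\ref{eqn:eps}) with $2\alpha$ in place of $\alpha$. The test that rejects when $\bar F(C)\le\alpha(1+\omega)$ has rejection probability $\alpha$ if $\delta=0$. It rejects more often than the one-sided $t$-test if $\delta>0$, and less often if $\delta<0$.
\end{thm}
\begin{proof}
Use the notation of the proof of Theorem \ref{thm:main} at level $2\alpha$, with $u=\alpha$, so that $g(z)=t(\alpha+\alpha z)$. The difference between the rejection probabilities is
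\[
\alpha\,\E^*\left[e^{-\zeta^2/2}\int_0^\omega e^{\lambda g(z)}\,dz\right].
\]
If $\delta=0$ this is $\alpha\E^*[\omega]=0$, because $\bl v$ is then independent of $\bs U$.

For $\delta$ of either sign, $L=R-\lambda t_0\geq R(1-t_0)\geq|\lambda|(1-t_0)$. Hence $|e^{\lambda g(z)}-e^{\lambda t_0}|\le|\lambda z|\mu\Gamma e^{\lambda t_0}$ for $|z|\le\bar\omega$. Applying Lemma \ref{lem:sphere} to $\mathrm{sign}(\delta)\bl v$ and $|\rho|$, and then using (\ref{eqn:loss}),
\[
\mathrm{sign}(\delta)\,\E_{\bl v}\int_0^\omega e^{\lambda g(z)}\,dz\geq\tfrac13e^{\lambda t_0}h|\rho|N\big[1-3\Gamma h|\lambda/\rho|\mu\big]\geq\tfrac13e^{\lambda t_0}h|\rho|N\,K(L).
\]
The integration over $(|\zeta|,q)$ proceeds as before, with the factor $1+e^{-2\lambda t_0}$ in $G$ replaced by $1/L$. This factor is also nonincreasing along rays, and it is integrable under the gamma distribution.
\end{proof}

\section{The effect of the number of covariates}

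\subsection{One or two covariates}

Call a test $\varphi(\bs y,\bl W)\in[0,1]$ \emph{conditionally valid} if $\E[\varphi\mid\bl W]\le\alpha$ almost surely whenever $\delta=0$. We now show that within this class the condition $r\geq3$ cannot be weakened. The argument uses the method of \citet{blyth_1951}, and the dimension enters as it does in \citet{brown_1971}.

Let $\bs\kappa=(\bl W^\top\bl W)^{-1}\bl W^\top\bl x$. If the rows of $\bl W$ are i.i.d.\ mean-zero normal vectors, then $\E\|\bs\kappa\|^2=\E[\mathrm{tr}(\bl W^\top\bl W)^{-1}]/n$, which is finite because $n\geq r+2$.

\begin{thm}
\label{thm:admissible}
In model (\ref{eqn:model}), let $r\in\{1,2\}$ and $\E\|\bs\kappa\|^2<\infty$. If a conditionally valid test $\varphi$ is at least as powerful as the two-sided $t$-test $\varphi_0$ at every alternative, then $\varphi=\varphi_0$ almost surely.
\end{thm}
\begin{proof}
Let $\tilde{\bs\beta}=(\bl W^\top\bl W)^{-1}\bl W^\top\bs y$. By sufficiency, and because $\varphi_0$ takes only the values zero and one, we may assume that $\psi=\varphi-\varphi_0$ is a function of $(\bl W,\tilde{\bs\beta},q,C)$. Continuity of the power functions gives $\E[\psi]\geq0$ at $\delta=0$. Conditional validity then forces $\E[\psi\mid\bl W]=0$ almost surely, and by continuity in $(\bs\beta,\sigma)$ one exceptional set serves for all null parameters. Given $\bl W$, the statistic $(\tilde{\bs\beta},q)$ is complete under the null hypothesis. Thus $\E_C[\psi]=0$ almost everywhere, where $\E_C$ integrates $C$ against $f$ with the other arguments fixed.

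Take $\sigma=1$ and $\delta=\pm1$, and write $\lambda=sq$ and $c=c_\alpha$. Since $\psi\le0$ where $|C|>c$ and $\psi\geq0$ where $|C|<c$,
\[
\E_C[\psi\cosh\lambda C]=-J,\qquad J=\E_C\big[|\psi|\,|\cosh\lambda C-\cosh\lambda c|\big].
\]
The density $f$ is bounded near $c$, so there is a constant $B$ such that $||C|-c|\le z$ has null probability at most $Bz$ for all $z>0$. Let $d=\E_C|\psi|$. Taking $z=d/(2B)$ and using $|\cosh\lambda C-\cosh\lambda c|\geq\lambda^2c\,||C|-c|/2$, we obtain $J\geq\lambda^2cd^2/(8B)$. Consequently
\begin{equation}
|\E_C[\psi\sinh\lambda C]|\le d\lambda e^\lambda\le A\sqrt J,\qquad A=e^q\sqrt{8B/c}.
\label{eqn:sinh}
\end{equation}

For $j\geq2$, let $k_j(\bs\beta)$ be $2-\log\|\bs\beta\|/\log j$, truncated to lie in $[0,1]$. Then $k_j$ has compact support and $k_j\to1$ pointwise. Because $r\le2$, we also have $\int\|\nabla k_j\|^2\to0$. Given $\bl W$, the distribution of $\tilde{\bs\beta}$ is $N_r(\bs\beta\pm\bs\kappa,(\bl W^\top\bl W)^{-1})$. Let $\pi_\pm$ be its density integrated against $k_j(\bs\beta)^2d\bs\beta$, so that $\pi_\pm\to1$ pointwise. Convolution does not increase Hellinger distance, and so
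\begin{equation}
\int(\sqrt{\pi_+}-\sqrt{\pi_-})^2\le\int[k_j(\bs\beta-\bs\kappa)-k_j(\bs\beta+\bs\kappa)]^2d\bs\beta\le4\|\bs\kappa\|^2\int\|\nabla k_j\|^2.
\label{eqn:hellinger}
\end{equation}

Now add the differences in power at $\delta=1$ and $\delta=-1$, and integrate against $k_j^2$. With the expectation taken over $\bl W$ and an independent $q\sim\chi_m$, (\ref{eqn:sinh}) gives
\begin{align*}
0&\le\E\int e^{-s^2/2}\left\{-(\pi_++\pi_-)J+|\pi_+-\pi_-|A\sqrt J\right\}d\tilde{\bs\beta}\\
&\le\E\int e^{-s^2/2}\left\{-\tfrac12(\pi_++\pi_-)J+A^2(\sqrt{\pi_+}-\sqrt{\pi_-})^2\right\}d\tilde{\bs\beta}.
\end{align*}
The second line uses $(\pi_+-\pi_-)^2\le2(\pi_++\pi_-)(\sqrt{\pi_+}-\sqrt{\pi_-})^2$ and the arithmetic-geometric mean inequality. Since $\E[A^2\|\bs\kappa\|^2]<\infty$, the contribution of the last term tends to zero by (\ref{eqn:hellinger}). Fatou's lemma then gives $J=0$ almost everywhere, and hence $\psi=0$ almost everywhere.
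\end{proof}

\subsection{Example: Many covariates}

The asymmetry permitted by (\ref{eqn:eps}) is slight. To see that the underlying effect need not be, we consider a much stronger adjustment and let $r$ grow with $n$. We use the FAB $p$-value of \citet{hoff_2019},
\[
p_b=1-|F_\nu(T+b)-F_\nu(-T)|,
\]
where $F_\nu$ is the $t_\nu$ distribution function. For fixed $b$ this is the $p$-value of the test that rejects for large $|T+b/2|$. We choose
\[
b=\sqrt{8/\pi}\times\mathrm{sign}(\bl x^\top\bl P\bs y)\times\frac as\times\frac{\tau\sqrt r}{\|\bl P\bs y\|}.
\]
This is a function of the indirect information, so $p_b$ is conditionally uniform under the null hypothesis for every $n$.

\begin{thm}
\label{thm:many}
Let $\bl W$ be spherical, and let $\sigma=1$ and $\delta\neq0$ be fixed. Suppose that, as $n\to\infty$, $r/n\to\gamma\in(0,1)$ and $\|\bl W\bs\beta\|^2/r\to\xi\in[0,\infty)$ in probability. Then at every level, the limiting power of the test based on $p_b$ strictly exceeds that of the $t$-test.
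\end{thm}
\begin{proof}
Take $\delta>0$, and use the representation $\bs U=\bs\eta+\rho\bl v$ from the proof of Theorem \ref{thm:main}. In probability, $a^2\to\gamma$ and $\tau\to1$, and both $\|\bs\eta\|^2/r$ and $\|\bs U\|^2/r$ converge to $1+\xi$. Also, $\bl v^\top\bs\eta$ is independent of $T$ and converges in distribution to $N(0,1+\xi)$. Thus $T$ and $b$ have independent limits, in which $T\sim N(\Delta,1)$ and $b=\pm b_0$ with probabilities $\Phi(\pm z)$. Here
\[
\Delta=\delta\sqrt{1-\gamma},\qquad z=\delta\sqrt{\gamma/(1+\xi)},\qquad \Delta b_0=z\sqrt{8/\pi}.
\]

For a given $b$, the limiting acceptance interval has endpoints $t_\pm=-b/2\pm k(b)$, where $k$ is even. Let $\phi$ be the standard normal density. Differentiating the level constraint gives $\phi(t_+)t_+'=\phi(t_-)t_-'=-w(b)$, where $w=\phi(t_+)\phi(t_-)/[\phi(t_+)+\phi(t_-)]$ is also even. The type II error $B(b)$ therefore satisfies
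\[
B'(b)=-2e^{-\Delta^2/2}e^{-\Delta b/2}\,w(b)\sinh\Delta k(b).
\]
Hence $B'(-b)=e^{\Delta b}B'(b)$, and so $B(-b_0)-B(0)<e^{\Delta b_0}[B(0)-B(b_0)]$.

Comparing the normal probability of a square with that of its inscribed disk gives $4\Phi(z)\Phi(-z)\le e^{-z^2/2}$. The derivative of $\log[\Phi(z)/\Phi(-z)]$ is therefore at least $\sqrt{8/\pi}$, so that $\Phi(z)/\Phi(-z)\geq e^{\Delta b_0}$. It follows that $\Phi(z)B(b_0)+\Phi(-z)B(-b_0)<B(0)$.
\end{proof}

As a numerical illustration, let $\alpha=0.05$, $\gamma=1/2$, $\xi=0$ and $\Delta=2$. The limiting power is 0.52 for the $t$-test and 0.62 for the FAB test. A one-sided $t$-test that is told the correct direction has limiting power 0.64.

\section{Discussion}

In a randomized experiment, the part of the treatment vector that happens to be explained by the covariates carries information about the treatment effect. The $t$-test discards this information. A FAB test can use it to choose between the two tails without changing its conditional level. With three or more normal covariates this can be done so that average power increases at every alternative, and with fewer it cannot.

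There is no conflict with the classical optimality of the $t$-test. For a given $\bl W$, our test is biased and has lower power at some parameter values. These values change with $\bl W$, and at any fixed parameter value the favorable designs outweigh the unfavorable ones. If the assumed covariate distribution is wrong then the gain may be lost, but the two-sided $p$-values and the interval remain exact.

Several questions are not answered here. The finite-sample gain established in Theorem \ref{thm:main} is small, and we have not shown that the stronger adjustment of Theorem \ref{thm:many} dominates the $t$-test for finite $n$. We do not claim that our tests are themselves admissible. Theorem \ref{thm:admissible} concerns conditionally valid tests in the reduced model (\ref{eqn:model}), and does not address competitors whose level varies with the design. Finally, the dominance proof averages over a continuum of designs, including very unbalanced ones. It does not apply to a binary treatment randomized over subjects whose covariates are held fixed.

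\end{document}
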